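\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fun}{Fun}
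\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}

\title[A uniform form of the BKLPR heuristics]{Cohomological vanishing for Weil representations and a uniform form of the BKLPR heuristics over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a global function field with $q$ constants, $q$ odd, and let $\nu$ be prime to $2q$. Assume that $A[\ell]$ is absolutely irreducible for each prime $\ell\mid\nu$. We show that the $\nu$-Selmer groups of the quadratic twists of $A$ of degree $n$ follow the Bhargava--Kane--Lenstra--Poonen--Rains distribution up to an error $O(\exp(-c\min(n,\log q)^2))$ in total variation, once $n$ exceeds a linear function of the genus and the conductor. The constants depend only on $\nu$ and $\dim A$. Wild ramification, small primes $\ell$, arbitrary component groups and prescribed local behavior of the twists are all allowed. The main input is a vanishing theorem for cohomology, proved directly in characteristic $p$, whose slope is an absolute constant.
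\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\nu$-Selmer group of an abelian variety $A$ over a global field $K$ is a finite group which contains $A(K)/\nu A(K)$, and so bounds the rank of $A$. A probabilistic model for it was proposed by Poonen and Rains \cite{PR} for prime $\nu$, and by Bhargava, Kane, Lenstra, Poonen and Rains \cite{BKLPR} in general.

Ellenberg and Landesman \cite[Theorem 1.1.2]{EL} confirmed this BKLPR model for quadratic twists over function fields in an iterated limit. The degree $n$ of the twist tends to infinity first, and the size $q$ of the constant field afterwards. Their theorem gives no rate in either variable. Besides irreducibility of $A[\ell]$ for $\ell\mid\nu$, it assumes that $A[\nu]$ is tame, that each $\ell$ exceeds $2\dim A+1$, that $\nu$ is prime to the component groups, and that $A$ has a multiplicative place of toric rank one.

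We replace the iterated limit by one inequality, uniform in $K$ and $A$, and we remove these four assumptions.

\subsection{Main results}

Here is a special case. Let $A$ be an elliptic curve over $\F_q(t)$ with a multiplicative place, and let $\ell\nmid 2q$ be a prime with $A[\ell]$ absolutely irreducible. Among the twists of degree $n$ unramified at the bad places, the proportion with trivial $\ell$-Selmer group tends to the predicted value as $n$ and $q$ grow \emph{in any manner}, provided that $n$ is at least a fixed multiple of the degree of the conductor. For $n\ge\log q$ the error decays faster than every power of $q$.

\begin{notation}\label{not:main}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, of odd characteristic $p$, with function field $K$. Let $Z$ be a nonempty finite set of places and $U=C-Z$. For $z\in Z$ fix a character $\chi_z:G_{K_z}\to\{\pm1\}$. Let $\Tw_n$ be the set of $\chi:G_K\to\{\pm1\}$ which restrict to the $\chi_z$ and whose ramification divisor on $U$ has degree $n$. Probabilities and expectations refer to the uniform measure on $\Tw_n$. We always assume that $n+\sum_{\chi_z\text{ ramified}}\deg z$ is even, since $\Tw_n$ is empty otherwise.

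Let $A/K$ be an abelian variety of dimension $r\ge1$ and conductor $\mathfrak n$, with good reduction on $U$. Put
\[B=2g+\deg Z+\deg\mathfrak n.\]
The twists $A_\chi$ with $\chi\in\Tw_n$ all have the same root number $(-1)^\epsilon$, $\epsilon\in\{0,1\}$; see Lemma \ref{lem:parity}. Write $\Sel_\nu^{\mathrm{BKLPR},\epsilon}$ for the BKLPR random group conditioned on rank $\epsilon$, and $\Sel_\nu^{\mathrm{BKLPR}}$ for the equal mixture of the two \cite[\S2.2]{EL}.
\end{notation}

\begin{theorem}\label{thm:main}
Let $\nu$ be prime to $2q$, and suppose that $A[\ell]$ is an absolutely irreducible $G_K$-module for each prime $\ell\mid\nu$. Then for $n\ge400B$,
\begin{equation}\label{eq:main}
\sum_H\left|\Prob(\Sel_\nu(A_\chi)\simeq H)-\Prob(\Sel_\nu^{\mathrm{BKLPR},\epsilon}\simeq H)\right|\le c_1\exp\left(-c_2\min(n,\log q)^2\right).
\end{equation}
The sum is over isomorphism classes of finite $\Z/\nu\Z$-modules, and $c_1,c_2>0$ depend only on $\nu$ and $r$.
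\end{theorem}

\begin{corollary}\label{cor:main}
Suppose also that some exponent of $\mathfrak n$ is odd. Let $\chi$ range over all quadratic characters unramified on $Z$ whose ramification divisor has even degree $n\ge400B$. Then \eqref{eq:main} holds for this family, with $\Sel_\nu^{\mathrm{BKLPR}}$ in place of $\Sel_\nu^{\mathrm{BKLPR},\epsilon}$.
\end{corollary}

Both are proved in \S\ref{ss:final}.

\begin{remark}
Corollary \ref{cor:main} contains \cite[Theorem 1.1.2]{EL}. The multiplicative place required there has conductor exponent one. Its inertia group acts on $A[\ell]$ through a transvection, so irreducibility implies absolute irreducibility. Finally, $B$ does not change under extension of constants. Some irreducibility assumption is necessary, as the square of an elliptic curve shows.
\end{remark}

\begin{remark}
For $\nu>1$ and $n\le\log q$, the bound \eqref{eq:main} is optimal apart from the constants. Indeed, $\dim\Sel_\ell(A_\chi)\le2r(n+B)$ by the Euler characteristic formula, while the model gives each dimension $d\equiv\epsilon\pmod 2$ probability $\gg\ell^{-d^2/2}$ \cite{PR}.

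The full conjecture predicts that the left side of \eqref{eq:main} tends to zero with $n$ for each fixed $q$. We do not prove this. For fixed $q$ we show only that its $\limsup$ is at most $c_1\exp(-c_2\log^2q)$. Nor do we treat the $2$-part or the $p$-part of the Selmer group.
\end{remark}

\begin{remark}
The theorem also gives the extension to $\ell^\infty$-Selmer groups suggested in \cite[Remark 1.1.4]{EL}. If $T$ is finite and $\ell^{a-1}T=0$, then $\Sel_{\ell^\infty}(A_\chi)\simeq(\Q_\ell/\Z_\ell)^\epsilon\oplus T$ exactly when $\Sel_{\ell^a}(A_\chi)\simeq(\Z/\ell^a\Z)^\epsilon\oplus T$, by the proof of Lemma \ref{lem:parity}. So one applies \eqref{eq:main} with $\nu=\ell^a$.
\end{remark}

We deduce Theorem \ref{thm:main} from an estimate for the moments in which $q$ need only be polynomial in $|H|$.

\begin{theorem}\label{thm:moments}
Let $A$ and $\nu$ be as in Theorem \ref{thm:main}, and let $H$ be a finite $\Z/\nu\Z$-module. If $q\ge(5|H|^{2r})^{200}$ and $n\ge200(B+2r\log_3|H|)$, then
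\[\left|\EE\,\#\Surj(\Sel_\nu(A_\chi),H)-|\Sym^2H|\right|\le q^{-n/100}.\]
\end{theorem}

This is a case of the next result, in which no abelian variety appears.

\begin{notation}\label{not:module}
Let $M$ be a finite $G_K$-module of order prime to $2q$, unramified on $U$. Put $\lambda=\log_3|M|$. Let $\beta_z\ge0$ be the largest slope of $M$ at $z$, and let $B$ now be any number with $B\ge2g+\sum_{z\in Z}(1+\beta_z)\deg z$. Let $\Omega$ be the group of $G_K$-equivariant alternating pairings $M\times M\to\overline K^\times$.

Fix $\xi_z\in H^1(K_z,M\otimes\chi_z)$ for $z\in Z$, and put $h^0=\prod_z|H^0(K_z,M\otimes\chi_z)|$. Call a class in $H^1(K,M\otimes\chi)$ \emph{primitive} if it does not come from a proper submodule of $M$. Let $\mathcal N(\chi)$ be the number of primitive classes which are unramified on $U$ and restrict to the $\xi_z$.
\end{notation}

\begin{theorem}\label{thm:module}
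Suppose that $\sum_z\inv_z\omega(\xi_z\cup\xi_z)=0$ for all $\omega\in\Omega$. If $q\ge(5|M|)^{200}$ and $n\ge200(B+\lambda)$, then
\[\left|h^0\,\EE\,\mathcal N(\chi)-|\Omega|\right|\le q^{-n/100}.\]
\end{theorem}

If the condition on the $\xi_z$ fails, then $\mathcal N(\chi)=0$ by global reciprocity.

\subsection{Overview of the proof}

As in \cite{EVW,EL}, moments are point counts on a finite cover of the space of twists. We do not compare different values of $n$, and we do not lift to characteristic zero. We show directly that the functions on the fibers of this cover, modulo explicit quadratic exponentials, form a local system with no cohomology in degrees below about $n/24$.

These functions form a Weil representation. When two branch points collide, it splits into pieces labeled by the elements of $M\oplus M^*$. Two facts are played against each other. First, no vector is invariant near a triple collision and has only the label zero. Second, a pair with a nonzero label has no invariants as it travels around the curve, apart from those coming from a smaller Weil representation. We divide the branch points into $n/3$ triples. One of the two facts applies to a fixed proportion of the triples, which gives a linear range. The smaller representations are removed all at once, at an additive cost of $\lambda$ degrees. This is why the slope does not depend on $M$.

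Together with an exponential bound on Betti numbers, this controls a number of moments proportional to $\min(n,\log q)$. Interpolation then recovers the distribution.

\subsection{Past work}

The closest result after \cite{EL} is due to Landesman and Levy \cite[Theorem 1.1.4]{LL}. Under the hypotheses of \cite{EL}, they show that the $H$-moment tends to $|\Sym^2H|$ as $n\to\infty$ once $q$ exceeds a computable constant depending on $H$. For class groups over $\F_q(t)$, Ma \cite{Ma2} obtains the error exponent $1/(4\operatorname{rk}H+6)$, up to $\varepsilon$, for large $q$. That is better than our $1/100$ in small rank, but \eqref{eq:main} requires an exponent independent of the rank. The limit in which $q$ grows first was treated in \cite{FLR} for the family of all elliptic curves.

Several of our tools have precedents. Theorem \ref{thm:vanishing} is an analogue of Putman's theorem on curves with level structure \cite{Pu}. Stable ranges independent of the coefficients appear, for algebraic representations, in \cite{MPPRW}. That vanishing of $H_0$ for a few points forces a vanishing line is due to Ellenberg and Shusterman \cite{ES}, and was sharpened by Ma \cite{Ma1}. Proposition \ref{prop:criterion} is a sheaf-theoretic relative of this, using Artin vanishing in the spirit of Sawin \cite{Sa}. Bounding Betti numbers by Euler characteristics of hyperplane sections is Katz's method \cite{Ka}. The link between invariants of Weil representations and Lagrangian subgroups is classical \cite{NRS}, and the functions of \S\ref{ss:quadratic} are a form of the lifting invariant \cite{Wo}.

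\subsection{Outline and conventions}

Section \ref{sec:setup} constructs the local systems. Section \ref{sec:criterion} proves a vanishing criterion, which is applied in Section \ref{sec:vanishing}. Section \ref{sec:betti} bounds Betti numbers. Sections \ref{sec:moments} and \ref{sec:distribution} deduce the moments and the distribution.

Fix $\nu$ prime to $2q$ with $\nu M=0$, and put $\Lambda=\Z/\nu\Z$. Let $E=\overline\Q_{\ell'}$ for a prime $\ell'\ne p$, and fix an injective character $\psi:\Lambda\to E^\times$. We write $\Fun$ for $E$-valued functions. Our $E$-local systems have finite monodromy, so are semisimple. A lisse sheaf is \emph{tame} if wild inertia acts trivially on its pullback to every discretely valued field containing $\overline\F_q$. For perverse sheaves and Artin vanishing we refer to \cite[\S4.1]{BBD}.

\section{The Selmer torsor and its Weil representation}\label{sec:setup}

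In this section we express $\mathcal N(\chi)$ as a number of fixed points of Frobenius, and we describe what happens when branch points collide.

\subsection{The space of twists}

Choose $f\in K^\times$ such that $\ord_zf\in\{0,1\}$ and $\sqrt f$ defines $\chi_z$ for each $z\in Z$. Put $R=\sum_{z\in Z}\ord_z(f)z$. Let $\Pic_Z$ be the scheme of line bundles on $C$ trivialized along $Z$. Map $\Sym^nU$ to $\Pic_Z$ by $D\mapsto(\mathscr O(D+R),1/f)$. Let $\overline X_n\to\Sym^nU$ be the pullback of the doubling map, and let $X_n$ be the part over the space $\Conf^nU$ of reduced divisors. Geometrically it is a torsor under a group of order $2^{2g+\deg Z-1}$.

A point of $\overline X_n$ gives a square root of $\mathscr O(D+R)$, hence a quadratic character $\chi$ on $U-D$. The trivialization identifies $\chi$ with $\chi_z$ on the henselization at each $z$, and does so in families. Every element of $\Tw_n$ comes from $2^{|Z|-1}$ points of $X_n(\F_q)$.

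\begin{lemma}\label{lem:count}
There is $\kappa\ge3^{-B}$, depending only on $U$, such that $|\#X_n(\F_q)-\kappa q^n|\le\kappa q^{4n/5}$ for $n\ge200B$.
\end{lemma}

\begin{proof}
The number of rational points over $D$ is $\frac12\sum_\eta\eta(\mathscr O(D+R),1/f)$, summed over the at most $2^B$ characters $\eta:\Pic_Z(\F_q)\to\{\pm1\}$. Summing over reduced $D$ gives
\[\sum_D\eta(D)u^{\deg D}=L_U(\eta,u)/\zeta_U(u^2).\]
Here $\zeta_U(u)=P(u)/(1-qu)$. By Weil's theorem, $P$ and the $L_U(\eta,u)$ for nonconstant $\eta$ are polynomials of degree at most $B-1$, with inverse roots of size at most $\sqrt q$. So each series is bounded by $5^B$ on $|u|=q^{-3/4}$, and only the two constant characters give a pole inside that circle. Cauchy's formula gives the main term with $\kappa=(1-1/q)P(1/q)/P(1/q^2)\ge3^{-B}$, and an error at most $10^Bq^{3n/4}$.
\end{proof}

\subsection{The Selmer torsor}

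For a lisse sheaf $I$ of $\Lambda$-modules on $U$, let $V(I)$ be the constructible sheaf on $\overline X_n$ with stalks $H^1_c((U-D)_{\overline\F_q},I\otimes\chi)$. It is lisse on $X_n$, because the family is locally constant near $Z$ and tame near $D$. At a point of multiplicity one in $D$, inertia acts by $-1$, and so has no cohomology. If there is such a point, all geometric cohomology of $I\otimes\chi$ lies in degree one. Then $H^1_c$ and $H^1$ are exact in $I$.

Define a complex $\mathscr M$ on $C\times\overline X_n$ as follows. Over $U$ it is $M\otimes\chi$, extended by zero along $D$. Over $Z$ it is $\Lambda[-1]$. The two parts are glued by the maps $\xi_z:\Lambda[-1]\to R\Gamma(K_z,M\otimes\chi_z)$. Its relative $H^1$ over $\overline X_n$ is an extension
\[0\to V(M)\to\widetilde V\to\Lambda^{Z(\overline\F_q)}\to0.\]
Let $\mathscr T\subset\widetilde V$ be the preimage of $(1,\dots,1)$, a torsor under $V(M)$. Over $X_n$, let $\mathscr T^{\prim}$ consist of the elements whose image in $H^1((U-D)_{\overline\F_q},M\otimes\chi)$ comes from no proper geometric subsheaf of $M$.

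\begin{lemma}\label{lem:points}
Over a point of $X_n(\F_q)$ with $n>0$, Frobenius has $h^0\mathcal N(\chi)$ fixed points on $\mathscr T^{\prim}$.
\end{lemma}

\begin{proof}
The geometric $H^0$ vanishes, so Frobenius-fixed classes are arithmetic classes. By construction of $\mathscr M$, there is an exact sequence
\begin{multline*}
0\to\bigoplus_zH^0(K_z,M\otimes\chi)\to H^1(C,\mathscr M)\\
\to H^1(U-D,M\otimes\chi)\oplus\Lambda^Z\to\bigoplus_zH^1(K_z,M\otimes\chi).
\end{multline*}
The last map sends $(s,(t_z))$ to $(s|_z-t_z\xi_z)$. So each class restricting to the $\xi_z$ has $h^0$ lifts. Such a class is trivial at the places of $D$, where the local $H^1$ vanishes. By exactness, a class comes from a unique smallest geometric subsheaf of $M$, and this subsheaf is Frobenius-stable if the class is. Hence the two notions of primitivity agree.
\end{proof}

\subsection{The Weil representation}\label{ss:weil}

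From here through Section \ref{sec:betti} we work over $\overline\F_q$ and identify $\mu_\nu$ with $\Lambda$. A \emph{submodule} is a lisse subsheaf on $U$. Put $M^*=\Hom(M,\mu_\nu)$ and $N=M\oplus M^*$, with the symmetric form $(m,m^*)\cdot(m_1,m_1^*)=m^*(m_1)+m_1^*(m)$.

On $X_n$ put $\VV=\widetilde V\oplus\widetilde V^\vee$, with the symplectic form $\langle(v,t),(v',t')\rangle=t'(v)-t(v')$. It acts projectively on $W=\Fun(\widetilde V)$ by
\begin{equation}\label{eq:rho}
(\rho(v,t)F)(s)=\psi\left(t(s)+\tfrac12t(v)\right)F(s+v).
\end{equation}
We have $\rho(w)\rho(w')=\psi(\frac12\langle w,w'\rangle)\rho(w+w')$, and $h\rho(w)h^{-1}=\rho(hw)$ for a monodromy operator $h$. We use the Stone--von Neumann theorem in the following form. If $\Gamma\subset\VV$ is isotropic, every character of $\Gamma$ occurs in $W$, and each eigenspace is irreducible under $\Gamma^\perp$.

By Poincar\'e duality, $\VV$ is $H^1$ of the sum of $\mathscr M$ and its dual, a complex equal to $N\otimes\chi$ on $U-D$. So $V(N)$ maps to $\VV$, and the symplectic form pulls back to the cup product. In particular $V(I)$ acts on $W$ for each isotropic submodule $I\subset N$. We call $I$ \emph{Lagrangian} if $I=I^\perp$.

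\subsection{Collisions of branch points}

Choose a connected Galois \'etale cover $\pi:U'\to U$ which trivializes $M$, and over which the map $u\mapsto\mathscr O(u-u_0)$ to $\Pic_Z$ lifts through doubling, for some $u_0\in U$. Let $C'$ be the smooth completion of $U'$. Adding these lifts, we can lift $U'^n\to\Sym^nU$ to $\overline X_n$, with image in any given component. Fix such a lift. Let $Y\subset U'^n$ be the locus where the coordinates have distinct images in $U$. It is a finite \'etale cover of a component of $X_n$.

Since $N$ is locally constant on $U$, the vanishing cycles at a collision are those of a node or a cusp of the double cover, tensored with $N$. Picard--Lefschetz theory \cite[Exp.~XV]{SGA7} therefore gives the following two descriptions. Each applies simultaneously to several collisions at different points of $U$.

\smallskip
\noindent\textbf{Pairs.} Let two coordinates meet, away from the others, and suppose some point of multiplicity one remains. The vanishing cycles define an injection $\delta:N\to\VV$, up to sign, with isotropic image. Let $\phi:\VV\to N$ be its adjoint. For every submodule $I$, the map $\delta|_I$ factors through $V(I)$, and $\phi(V(I))=I$. The stalks of $\VV$ and $V(I)$ at the collision are the kernels of $\phi$. Modulo the image of $\delta$, they are the groups attached to the configuration with the pair deleted, with the same pairing. The local monodromy is $1+u\delta\phi$ for a unit $u$.

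\smallskip
\noindent\textbf{Triples.} Let $z\in C'^n$ have three coordinates equal to a point of $U'$, and no other coordinate with the same image in $C$. Locally there, $\chi$ is given by $\sqrt{(t-t_1)(t-t_2)(t-t_3)}$, times a quadratic character $\eta$ of the other coordinates which ramifies only where these lie over $Z$. Let $\Phi$ be $H^1(-,\Lambda)$ of the corresponding elliptic curve, twisted by $\eta$. The cup product on $\Phi$ is perfect, so on an \'etale neighborhood of $z$ the vanishing cycles split off:
\begin{equation}\label{eq:triple}
\begin{gathered}
\widetilde V=(M\otimes\Phi)\oplus\widetilde V',\qquad\VV=(N\otimes\Phi)\perp\VV',\\
V(I)=(I\otimes\Phi)\oplus V'(I).
\end{gathered}
\end{equation}
By the description of pairs and purity of the branch locus, the primed summands extend as lisse sheaves across the three diagonals $t_i=t_j$. For the pair $t_1=t_2$ we have $\delta(x)=x\otimes\alpha$ with $\alpha\in\Phi$. The monodromy $\sigma$ around $t_2=t_3$ satisfies $\langle\alpha,\sigma\alpha\rangle\in\Lambda^\times$.

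\begin{lemma}\label{lem:tame}
The sheaf $W$ is tame on $Y$. Its direct image is tame on each stratum where disjoint pairs collide and some point of multiplicity one remains.
\end{lemma}

\begin{proof}
The inclusion $M\subset\pi_*\pi^*M$ embeds $V(M)$ in $M\otimes H^1_c(U'-\pi^{-1}D,\Lambda\otimes\chi)$. Consider a point of $Y$ over a discretely valued field. The curve $C'$ has good reduction and all the deleted points are rational. Blowing up gives a semistable model on which they are disjoint sections. Since $p$ is odd, $\chi$ is tame on this model, so wild inertia acts trivially on its nearby cycles \cite{Na}. Hence $V(M)$ is tame.

A $p$-group acting trivially on the graded pieces of a filtered $\Lambda$-module acts trivially. So $\widetilde V$ and $W$ are tame. Along a stratum, the nearby fiber of $\widetilde V$ is filtered by copies of $M$, on which the monodromy acts by signs, and by the group for the remaining points. The same argument applies.
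\end{proof}

\section{A vanishing criterion}\label{sec:criterion}

In this section we show that a sheaf with no local sections at many independent collisions has no cohomology in low degree.

\subsection{A K\"unneth formula}

\begin{lemma}\label{lem:kunneth}
Let $J_i:Y_i\to P_i$ be dense open immersions of varieties for $i=1,2$, with $P_1$ smooth. Work on a scheme \'etale over $P_1\times P_2$. Let $\mathscr B\in D^b_c(Y_1)$, and let $\mathscr K'$ be a constructible complex over $P_1\times Y_2$. Suppose that, for each stratum $Q$ of some stratification of $Y_2$, its cohomology sheaves are lisse over $P_1\times Q$, with finite monodromy, and tame over $Y_1\times Q$. Then
\[RJ_{1*}\mathscr B\otimes R(1\times J_2)_*\mathscr K'\xrightarrow{\ \sim\ }R(J_1\times J_2)_*(\mathscr B\otimes\mathscr K').\]
\end{lemma}

\begin{proof}
We may assume that $\mathscr K'$ is the extension by zero of a lisse sheaf over $P_1\times Q$. Choose a generically \'etale alteration of the closure of $Q$ in $P_2$ which is smooth, with normal crossings boundary \cite{dJ}. By Abhyankar's lemma, the pullback of $\mathscr K'$ comes \'etale locally from the second factor. For that pullback the claim is the usual K\"unneth formula \cite[Th.~finitude]{SGA45}. By noetherian induction we may shrink $Q$ until the alteration is finite \'etale over it. Then $\mathscr K'$ is a summand of the direct image of its pullback, and both sides commute with proper direct image.
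\end{proof}

\subsection{The criterion}

Let $C'\to C$ be any finite map of smooth projective curves, and let $J:Y\to C'^m$ be a dense open immersion. Fix $t$ disjoint nonempty sets of coordinates, called \emph{blocks}. Fix $y\in C'^m$ such that two coordinates of $y$ have the same image in $C$ exactly when they lie in one block. A block is \emph{isolated} at $z\in C'^m$ if $z$ agrees with $y$ on the block and no other coordinate of $z$ has that image in $C$.

\begin{proposition}\label{prop:criterion}
Let $\mathscr K\in D^b_c(Y)$. For $z\in C'^m$, let $T$ be the set of isolated blocks and $P_1$ the space of their coordinates. Assume that, \'etale locally at every $z$, we have $Y=\prod_{j\in T}Y_j\times Y'$ and $\mathscr K$ is a direct sum of complexes $\bigotimes_{j\in T}\mathscr B_j\otimes\mathscr K'$ such that:
\begin{enumerate}
\item $\mathscr B_j$ comes from $Y_j$, and the stalk at $y$ of its derived direct image lies in degrees $\ge1$;
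\item $\mathscr K'$ extends to an object of $\pD^{\ge m}$ over $P_1\times Y'$ satisfying the hypothesis of Lemma \ref{lem:kunneth}.
\end{enumerate}
Then $H^i(Y,\mathscr K)=0$ for $i<t/2$.
\end{proposition}

\begin{proof}
For a set $F$ of coordinates, let $O_F\subset C'^m$ be the locus where $z_i\ne y_i$ exactly for $i\in F$. The $O_F$ are affine and stratify $C'^m$. So $R\Gamma(Y,\mathscr K)$ is an iterated extension of the $R\Gamma_c(O_F,RJ_*\mathscr K)$. By Artin vanishing, it suffices to show that $(RJ_*\mathscr K)|_{O_F}\in\pD^{\ge t/2}$.

This can be checked near a point $z\in O_F$. Each coordinate in $F$ prevents at most two blocks from being isolated: its own, and one whose image it meets. Hence $|T|\ge t-2|F|$. The direct image of $\mathscr K'$ lies in $\pD^{\ge m}$. Since $O_F$ is locally cut out by $m-|F|$ equations, its restriction to $O_F$ lies in $\pD^{\ge|F|}$. By Lemma \ref{lem:kunneth} and (1), $(RJ_*\mathscr K)|_{O_F}$ lies in $\pD^{\ge|F|+|T|}$ near $z$. Finally, $|F|+|T|\ge t/2$.
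\end{proof}

We will also use a simple \emph{fiber principle}. Given a smooth map of smooth varieties, suppose that a lisse sheaf has no cohomology below degree $d$ on each fiber, or on a finite \'etale cover of each fiber. Then it has none below degree $d$ on the total space. This follows from Poincar\'e duality and the Leray spectral sequence with compact supports.

\section{Vanishing of cohomology}\label{sec:vanishing}

In this section we prove our main geometric result. The notation is that of Section \ref{sec:setup}.

\subsection{The statement and the strata}

\begin{theorem}\label{thm:vanishing}
Let $L$ run over the Lagrangian submodules of $N$. Then
\[H^i\Big(X_n,\ W\Big/\sum_LW^{V(L)}\Big)=0\qquad\text{for }i<\frac n{24}-\lambda-1.\]
\end{theorem}

We may assume $n\ge24$, and we may work on $Y$. Put $k=\lfloor n/3\rfloor$. Fix an isotropic submodule $I_0$ which is not Lagrangian. We will show that
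\begin{equation}\label{eq:goal}
H^i\Big(Y,\ W^{V(I_0)}\Big/\sum_{I\supsetneq I_0}W^{V(I)}\Big)=0\qquad\text{for }i<\frac k8-\lambda,
\end{equation}
where $I$ runs over isotropic submodules. This implies the theorem. Indeed, by semisimplicity and descending induction on $I_0$, every constituent of $W/\sum_LW^{V(L)}$ occurs in one of these quotients.

Group $3k$ of the coordinates into triples $(a_j,b_j,c_j)$. Let $Y^+\subset U'^n$ be the open set obtained from $Y$ by allowing the collisions $a_j=b_j$ and no others. For $S\subset\{1,\dots,k\}$, let $\iota_S:Y_S\to Y^+$ be the stratum where exactly the pairs in $S$ collide. Let $\VV_S$, $V_S(I)$ and $W_S$ be the restrictions to $Y_S$ of the underived direct images of $\VV$, $V(I)$ and $W$. We view their fibers inside the fibers at a nearby point of $Y$.

For a \emph{label} $x\in N^S$, let $W_x\subset W$ be the subspace on which $\rho(\delta_jx')=\psi(x_j\cdot x')$ for all $j\in S$ and $x'\in N$. Then $W_x$ is irreducible under $\VV_S$, and $\rho(v)$ shifts $x_j$ by $\phi_j(v)$. The local monodromies act on $W_x$ by scalars, so $W_S$ is the sum of some of the $W_x$. Globally, each $x_j$ is defined up to sign.

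For isotropic $I\supset I_0$, let $W_S(I)\subset W_S$ consist of the vectors which are fixed by $V_S(I)$ and involve only labels with $x_j\notin I_0$ for all $j\in S$. Define a complex $W_S(\bullet)$ whose term in degree $-d$ is
\[\bigoplus_{I_0\subsetneq I_1\subsetneq\dots\subsetneq I_d}W_S(I_d),\]
the sum being over chains of isotropic submodules. The differential is the alternating sum of the maps omitting $I_1,\dots,I_d$. An isotropic subgroup has odd order at most $|M|$, so the complex lies in degrees $\ge-\lambda$. The quotient in \eqref{eq:goal} is $\mathscr H^0(W_\emptyset(\bullet))$.

\subsection{Moving one pair}

Fix a point of $Y_S$ and an index $j\in S$. Let $\Sigma\subset U$ be the complement of the images of the coordinates other than $a_j,b_j$. The pair $a_j=b_j$ can move on $\pi^{-1}\Sigma$. As it moves, $\chi$ and its trivializations along $Z$ stay fixed, since they come from a square root of a fixed class in $\Pic_Z$. Let $\Sigma''$ be the connected double cover of $\pi^{-1}\Sigma$ defined by $\chi$. The group $\Pi_j=\pi_1(\Sigma'')$ acts on $W_S$ and preserves labels.

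\begin{lemma}\label{lem:move}
Let $w\in W_x\subset W_S$ be nonzero and fixed by $\Pi_j$. Then the submodule $I$ generated by $x_j$ is isotropic, and $w$ is fixed by $V_S(I)$.
\end{lemma}

\begin{proof}
A class in $\VV_S/\delta_jN$ restricts to a torsor under $N\otimes\chi$ on $\Sigma$. Its lifts to $\VV_S$ are the trivializations of that torsor at the position of the pair. Hence $h\in\Pi_j$ acts on $\VV_S$ by
\begin{equation}\label{eq:holonomy}
hv=v+\delta_j(v(h)),
\end{equation}
where $v(h)\in N$ is the holonomy of the torsor. By Poincar\'e duality, $x_j\cdot v(h)=\langle\gamma_h,v\rangle$, where $\gamma_h\in V_S(I)$ lifts the cycle $\pm h\otimes x_j$ in $H_1(\Sigma,I\otimes\chi)=V_S(I)/\delta_jI$. So $h$ and $\rho(\gamma_h)$ conjugate $\rho(\VV_S)$ in the same way on $W_x$. By Schur's lemma,
\begin{equation}\label{eq:wilson}
h=c(h)\rho(\gamma_h)\quad\text{on }W_x
\end{equation}
for a scalar $c(h)$. The map $\pi_*\Lambda\to I$ given by $x_j$ is surjective, and $H_1(\Sigma,-\otimes\chi)$ is exact. Hence the $\gamma_h$ and $\delta_jI$ generate $V_S(I)$. Thus $w$ is an eigenvector of all of $\rho(V_S(I))$, so $V_S(I)$ is isotropic. This property holds on the whole connected stratum. Applying \eqref{eq:triple} to $c_1,c_2,c_3$ shows that $I$ is isotropic. In particular $\delta_jI$ fixes $w$.

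It remains to prove $c(h)=1$. First take $S=\{j\}$, and lift $h$ to an operator on the nearby fiber $W$. On the piece of label zero, $h$ is a scalar by the argument above. This scalar is $1$, because that piece contains the indicator function of $\delta_jM$.

Let $W^\circ\ne0$ be the space fixed by the isotropic group $V(I)+\delta_j(I^\perp)$. It is stable under $h$. Its labels lie in $I$, and $V(I)$ permutes these labels transitively. So $W^\circ$ projects injectively both to the piece of label zero and to $W_x$. The first projection shows that $h$ fixes $W^\circ$. Hence $h$ fixes the image of $W^\circ$ in $W_x$. So does $\rho(\gamma_h)$, and therefore $c(h)=1$.

For general $S$, the curve $\Sigma''$ is a fiber of a smooth family over the other coordinates, whose generic fiber is the corresponding curve for $Y_{\{j\}}$. By Abhyankar's lemma, $W_{\{j\}}$ extends to a lisse sheaf on this family after a ramified base change. The identity $h=\rho(\gamma_h)$ then specializes from the generic fiber.
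\end{proof}

\begin{lemma}\label{lem:noinv}
For $j\in S$, the cohomology sheaves of $W_S(\bullet)$ have no nonzero $\Pi_j$-invariants.
\end{lemma}

\begin{proof}
Fix a label $x$, and put $F(I)=(W_S(I)\cap W_x)^{\Pi_j}$. We must show that the complex formed from $F$ is exact. We may assume $F(I_0)\ne0$. Since $\delta_jI\subset V_S(I)$, we have $F(I)=0$ unless $x_j\in I^\perp$. By Lemma \ref{lem:move}, the submodule $I'$ generated by $I_0$ and $x_j$ is therefore isotropic. It is strictly larger than $I_0$, as $x_j\notin I_0$.

Only the poset of isotropic $I\supsetneq I_0$ orthogonal to $x_j$ contributes. On this poset $F(I)=F(I+I')$, by Lemma \ref{lem:move} again. So the prism homotopies attached to $I\subset I+I'\supset I'$ are defined with coefficients in $F$. They contract the poset to $I'$. Since $F(I')=F(I_0)$, the augmented complex is exact.
\end{proof}

\subsection{Strata with many pairs}

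\begin{lemma}\label{lem:pairs}
The complex $R\Gamma(Y_S,W_S(\bullet))$ lies in degrees $\ge|S|/6-\lambda$.
\end{lemma}

\begin{proof}
Let $\mathscr H$ be a cohomology sheaf of $W_S(\bullet)$. We show that it has no cohomology below degree $|S|/6$. By the fiber principle we may fix the unpaired coordinates. Let $\Sigma$ now be the complement of their images, and define $\Sigma''$ as before. We work on the open subset of $\Sigma''^S$ where the images in $U$ are distinct. There the labels are constant, so we may assume that $\mathscr H$ has a single label.

By \eqref{eq:holonomy}, a small loop of one pair around another acts trivially on $\VV_S$. It therefore acts on $\mathscr H$ by a scalar. Call $j$ and $j'$ \emph{linked} if this scalar differs from $1$ along some component of the divisor where their images meet. Choose a maximal collection of disjoint linked couples, and let $t$ be their number.

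Take these couples as blocks, with $y$ on the components just mentioned. Near isolated blocks, $\mathscr H$ is a product of nontrivial Kummer sheaves, one for each block, and a tame local system which extends across those components. The derived direct image of a nontrivial Kummer sheaf has zero stalk on its divisor. Proposition \ref{prop:criterion} gives vanishing below degree $t/2$.

The remaining $s=|S|-2t$ indices are mutually unlinked. Fix the other pairs, and remove their images from $\Sigma$. Then $\mathscr H$ extends to a tame local system on $\Sigma''^s$. The tame fundamental group of a product of curves is the product of their tame fundamental groups \cite[Th\'eor\`eme 5.1]{Or}. So, by Lemma \ref{lem:noinv}, $\mathscr H$ is a sum of external products of nontrivial irreducible local systems.

Let $J$ be the inclusion of the configuration space in $\Sigma''^s$. The sheaf $R^aJ_*E$ is a sum of constant sheaves on intersections of diagonals of codimension $a$ \cite{To}. Each such intersection leaves at least $s-2a$ factors free, so $\mathscr H$ has no cohomology on it below degree $s-2a$. The Leray spectral sequence gives vanishing below degree $\min_a\max(a,s-a)\ge s/2$.

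Finally, $\max(t,|S|-2t)/2\ge|S|/6$.
\end{proof}

\subsection{Strata with few pairs}

Let $\mathscr R$ be the derived direct image of $E$ from the complement of the diagonal $\Delta\subset U'^2$. Since $H^2(U',E)=0$, there is a map $\mathscr R\to E_\Delta$ which is restriction on $\mathscr H^0$. Represent it by a map of complexes. Let $\mathscr R_j$ be the pullback of $\mathscr R$ to $Y^+$ by $(a_j,b_j)$, and put
\[\mathscr C_S(I)=\iota_{S*}W_S(I)\otimes\bigotimes_{j\notin S}\mathscr R_j\simeq R\iota_{S*}W_S(I).\]
The isomorphism holds because $W_S(I)$ is locally a sum of Kummer sheaves.

For $j\notin S$, restrict to $a_j=b_j$, project to the labels with $x_j\notin I_0$, and apply $\mathscr R\to E_\Delta$. This defines a map $\mathscr C_S(I)\to\mathscr C_{S\cup\{j\}}(I)$. These maps form a commutative cube of complexes, functorial in $I$. Let $\mathscr K_S(I)$ be the total complex of the face $\{S'\supset S\}$, with $\mathscr C_{S'}(I)$ placed in degree $|S'|-|S|$. By induction on the dimension of the cube, $\mathscr C_\emptyset(I)$ is an iterated extension of the $\mathscr K_S(I)$, functorially in $I$.

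\begin{lemma}\label{lem:triples}
The complex $R\Gamma(Y^+,\mathscr K_S(I))$ lies in degrees $\ge(k-|S|)/2$.
\end{lemma}

\begin{proof}
The complex is supported where $a_j=b_j$ for all $j\in S$. This locus is an open subset of $C'^m$ with $m=n-|S|$. We apply Proposition \ref{prop:criterion}, taking the triples outside $S$ as blocks.

Near a point with isolated blocks $T$, \eqref{eq:triple} gives $W=\bigotimes_{j\in T}\Fun(M\otimes\Phi_j)\otimes\Fun(\widetilde V')$. The groups $V_{S'}(I)$ and the label conditions decompose in the same way. Hence $\mathscr K_S(I)=\bigotimes_{j\in T}\mathscr B_j\otimes\mathscr K'$. Here $\mathscr B_j$ is the fiber of the $j$th edge map, formed from $\Fun(M\otimes\Phi_j)$. The complex $\mathscr K'$ is the total complex in the other directions, formed from $\Fun(\widetilde V')$. We split $\mathscr B_j$ into even and odd functions, and move the twist $\eta$ of the odd part into $\mathscr K'$. Then $\mathscr B_j$ comes from the coordinates of its block.

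The complex $\mathscr K'$ extends across the diagonals of the isolated blocks. It is built from derived direct images of local systems on strata of dimension $n-|S'|$, placed in degree $|S'|-|S|$. So it lies in $\pD^{\ge m}$. Together with Lemma \ref{lem:tame}, this gives condition (2).

For condition (1), note that $\mathscr B_j$ lies in degrees $\ge0$. A local section of $\mathscr H^0(\mathscr B_j)$ near the triple point is a monodromy-invariant vector $w\in\Fun(M\otimes\Phi_j)$ all of whose labels lie in $I_0$. Such a vector is fixed by $\rho(x\otimes\alpha)$ for all $x\in I_0^\perp$. By invariance, it is also fixed by $\rho(x'\otimes\sigma\alpha)$ for all $x'\in I_0^\perp$. The commutator of these two operators is $\psi(\langle\alpha,\sigma\alpha\rangle\,x\cdot x')$. As $I_0$ is not Lagrangian, $I_0^\perp$ is not isotropic, so some commutator differs from $1$. Hence $w=0$.
\end{proof}

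\subsection{Proof of Theorem \ref{thm:vanishing}}

Form $\mathscr C_S(\bullet)$ and $\mathscr K_S(\bullet)$ from chains of submodules, as for $W_S(\bullet)$. By Lemma \ref{lem:triples}, $R\Gamma(\mathscr K_S(\bullet))$ lies in degrees $\ge(k-|S|)/2-\lambda$. By Lemma \ref{lem:pairs}, applied to all $S'\supset S$, it also lies in degrees $\ge|S|/6-\lambda$. The larger of these bounds is at least $k/8-\lambda$. So $R\Gamma(Y,W_\emptyset(\bullet))$ lies in degrees $\ge k/8-\lambda$. By semisimplicity, $\mathscr H^0(W_\emptyset(\bullet))$ is a direct summand of $W_\emptyset(\bullet)$. This proves \eqref{eq:goal}.\qed

\section{Bounding the Betti numbers}\label{sec:betti}

In this section we bound the remaining cohomology. Put $e=|M|$. Let $\mathscr W$ be the direct image of $\Fun(\mathscr T)$ on $\Conf^nU$. We write $\mathrm{Eu}$ for the Euler characteristic with compact supports.

\subsection{Euler characteristics}

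Vidal attaches to a normal variety a set of \emph{wild} elements of its fundamental group. They are pro-$p$ elements, and the set is functorial and closed under powers. Say that two virtual constructible $\F_\ell$-sheaves, $\ell\ne p$, are \emph{equivalent} if, on the strata of some stratification, they are lisse and their Brauer characters agree on wild elements. Her theorem \cite{Vi} states that direct image with compact supports preserves equivalence. In particular, equivalent sheaves have the same Euler characteristic.

\begin{lemma}\label{lem:euler}
Let $Q\subset\Conf^nU$ be the locus of divisors containing $m$ given distinct points of $U$. Then $|\mathrm{Eu}(Q,\mathscr W)|\le(4e)^B4^{-m}(5e)^n$.
\end{lemma}

\begin{proof}
Let $I$ be a simple subquotient of $M$. Since $p$ is odd, $I\otimes\chi$ is equivalent to $I$ on the universal open curve. Hence $V(I)$ is equivalent to $\bigoplus_{x\in D}I_x$ minus a constant virtual sheaf of rank $\mathrm{Eu}(U,I)$. By the Grothendieck--Ogg--Shafarevich formula, $|\mathrm{Eu}(U,I)|\le B\dim I$.

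For a pro-$p$ element $\tau$, taking invariants is exact on $\Lambda$-modules, and $\mathscr T^\tau$ is nonempty. So for wild $\tau$ on a suitable stratification,
\[|\mathscr T^\tau|=|V(M)^\tau|=c_0\,\Big|\Big(\bigoplus_{x\in D}M_x\Big)^\tau\Big|,\]
with a rational constant $0<c_0\le e^B$. Let $\mathscr E=\Fun(M)$, and let $\mathscr E^{(n)}$ have fibers $\bigotimes_{x\in D}\mathscr E_x$. Apply Vidal's theorem to the permutation sheaves just compared, and to the Galois $2$-cover $X_n\to\Conf^nU$. This gives
\[|\mathrm{Eu}(Q,\mathscr W)|\le(2e)^B\,|\mathrm{Eu}(Q,\mathscr E^{(n)})|.\]

Put $G(u)=\sum_n\mathrm{Eu}(\Conf^nU,\mathscr E^{(n)})u^n$. Let $\mathscr L_i\subset\mathscr E^{\otimes i}$ be the degree $i$ part of the free Lie superalgebra on odd generators $\mathscr E$. For an automorphism $h$ of a fiber of $\mathscr E$, the Poincar\'e--Birkhoff--Witt theorem gives
\[1+u\operatorname{tr}(h\mid\mathscr E)=\prod_{i\ge1}\det(1-u^ih\mid\mathscr L_i)^{(-1)^i}.\]
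Take the Euler product over $U$, for every finite extension of $\F_q$. The trace formula turns this into an identity of virtual Frobenius modules. Taking dimensions gives
\[G(u)=\prod_{i\ge1}(1-u^i)^{(-1)^i\mathrm{Eu}(U,\mathscr L_i)}.\]
The slopes of $\mathscr L_i$ at $z$ are at most $\beta_z$, so $|\mathrm{Eu}(U,\mathscr L_i)|\le Be^i$. Hence $|G(u)|\le2^B$ for $|u|\le1/(5e)$. Finally, $\mathrm{Eu}(Q,\mathscr E^{(n)})$ is the coefficient of $u^n$ in $G(u)(eu/(1+eu))^m$. Apply Cauchy's estimate on $|u|=1/(5e)$.
\end{proof}

\subsection{From Euler characteristics to Betti numbers}

\begin{proposition}\label{prop:betti}
We have $\sum_i\dim H^i_c(X_n,\Fun(\mathscr T))\le(4e)^B(n+1)(5e)^n$.
\end{proposition}

\begin{proof}
Write $b$ for the sum of the Betti numbers. Let $\mathscr K$ be perverse on $\Sym^dC$. For $y\in U$, let $\iota:\Sym^{d-1}C\to\Sym^dC$ add the point $y$. The complement of its image is affine. By Artin vanishing, $H^i(\mathscr K)$ injects into $H^i(\iota^*\mathscr K)$ for $i<0$, and is a quotient of $H^i(\iota^!\mathscr K)$ for $i>0$. Hence
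\[b(\mathscr K)\le|\mathrm{Eu}(\mathscr K)|+2b(\iota^*\mathscr K)+2b(\iota^!\mathscr K).\]
For all but finitely many $y$, the image of $\iota$ contains the support of no constituent of $\mathscr K$. Then $\iota^*\mathscr K[-1]$ and $\iota^!\mathscr K[1]$ are perverse. They have the same class in the Grothendieck group, by Laumon's theorem that $Rf_*$ and $Rf_!$ agree on Grothendieck groups over an algebraically closed field \cite{La}.

Start with the extension by zero of $\mathscr W[n]$, which is perverse since $\Conf^nU$ is affine, and iterate. After $m$ steps we have $2^m$ perverse sheaves, each counted with weight $2^m$. Each has Euler characteristic $\pm\mathrm{Eu}(Q,\mathscr W)$, with $Q$ as in Lemma \ref{lem:euler}. Summing over $0\le m\le n$ gives the bound.
\end{proof}

\section{Evaluating the moments}\label{sec:moments}

In this section we identify the contribution of the Lagrangians and count points.

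\subsection{Quadratic functions on the torsor}\label{ss:quadratic}

Let $\omega$ be a geometrically invariant alternating pairing on $M$, viewed as a map $M\to M^*$. The pairing $(\omega v)(v')$ on $V(M)$ is symmetric. So on each fiber there is a function $\mathfrak q_\omega:\mathscr T\to\Lambda$, unique up to a constant, with
\begin{equation}\label{eq:quad}
\mathfrak q_\omega(s+v)=\mathfrak q_\omega(s)+(\omega v)(s)+\tfrac12(\omega v)(v)\qquad(v\in V(M)).
\end{equation}
Let $\mathscr Q\subset\Fun(\mathscr T^{\prim})$ be spanned by the functions $\psi(-\mathfrak q_\omega)$. It is a local system defined over $\F_q$.

\begin{lemma}\label{lem:quad}
Assume the hypotheses of Theorem \ref{thm:module}.
\begin{enumerate}
\item Restriction to $\mathscr T^{\prim}$ maps $W^{V(L)}$ into $\mathscr Q$ for every Lagrangian $L$.
\item At each point of $X_n(\F_q)$, Frobenius has trace $|\Omega|$ on $\mathscr Q$.
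\end{enumerate}
\end{lemma}

\begin{proof}
Let $M'$ be the projection of $L$ to $M$, so that $L\cap M^*$ is the annihilator of $M'$. By \eqref{eq:rho}, a function in $W^{V(L)}$ is supported on classes which vanish modulo $M'$. If $M'\ne M$, these are not primitive. If $M'=M$, then $L$ is the graph of some $\omega$, and \eqref{eq:rho} shows that the function is a multiple of $\psi(-\mathfrak q_\omega)$ on $\mathscr T$. This proves (1).

We next show that the functions $\psi(-\mathfrak q_\omega)$ are linearly independent on $\mathscr T^{\prim}$. Let $m_1,\dots,m_d$ generate the group $M$, with $d\le\lambda$. Apply \eqref{eq:triple} to $2d$ triples. Choose $s\in\mathscr T$ with components $m_j\otimes\alpha$ in the first $d$ triples and zero in the last $d$. Let $v$ range over the sum of the last $d$ summands $M\otimes\Phi_j\simeq M^2$, and write $v=(v_j,v_j')_j$. Then $s+v$ is primitive. For suitable bases of the $\Phi_j$,
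\[\mathfrak q_\omega(s+v)-\mathfrak q_\omega(s)=\sum_j\omega(v_j,v_j').\]
Every element of $\wedge^2M$ is a sum of $d$ pure wedges. Independence now follows from the independence of the characters of $\wedge^2M$.

Frobenius permutes the lines spanned by these functions as it permutes the pairings. So it remains to show that $\mathfrak q_\omega$ is Frobenius-invariant for $\omega\in\Omega$. Let $\mathscr P$ be the complex on $C$ obtained by gluing $\mu_\nu$ on $U$ to $\Lambda[-2]$ on $Z$ along the classes $\omega(\xi_z\cup\xi_z)$. By construction, $\omega$ extends to a map $\mathscr M\otimes^{\mathbf L}\mathscr M\to\mathscr P$ over $\F_q$. For $s\in\mathscr T$, the square $s\cup s\in H^2(C_{\overline\F_q},\mathscr P)$ lies over $(1,\dots,1)$, up to a fixed sign. The classes over this vector form a torsor under $H^2_c(U_{\overline\F_q},\mu_\nu)=\Lambda$.

The obstruction to lifting $(1,\dots,1)$ to $H^2(C,\mathscr P)$ lies in $H^3_c(U,\mu_\nu)=\Lambda$. Up to sign it is $\sum_z\inv_z\omega(\xi_z\cup\xi_z)$, which vanishes. So the torsor has a Frobenius-fixed point $t_0$. The function $\frac12(s\cup s-t_0)$ is Frobenius-invariant and satisfies \eqref{eq:quad}.
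\end{proof}

\subsection{Proof of Theorem \ref{thm:module}}

Put $\mathscr F=\Fun(\mathscr T^{\prim})/\mathscr Q$. By Lemmas \ref{lem:points} and \ref{lem:quad}, its trace function is $h^0\mathcal N(\chi)-|\Omega|$. This is real, so it is also the trace function of $\mathscr F^\vee$. By Lemma \ref{lem:quad}, Theorem \ref{thm:vanishing} and Poincar\'e duality, the geometric cohomology $H^i_c(X_n,\mathscr F^\vee)$ vanishes for $i>2n-n/24+\lambda+1$. Moreover $\mathscr F^\vee$ is a summand of $\Fun(\mathscr T)$.

Lemma \ref{lem:count} gives $\#X_n(\F_q)\ge4^{-B}q^n$. The trace formula, Deligne's bounds and Proposition \ref{prop:betti} now give
\[\left|h^0\,\EE\,\mathcal N(\chi)-|\Omega|\right|\le(16e)^B(n+1)(5e)^n\,q^{-n/48+(\lambda+1)/2}.\]
By hypothesis, $(16e)^B(n+1)(5e)^n\le(5e)^{3n/2}\le q^{3n/400}$ and $(\lambda+1)/2\le n/400$. So the right side is at most $q^{n/100-n/48}\le q^{-n/100}$.\qed

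\subsection{Proof of Theorem \ref{thm:moments}}\label{ss:selmer}

For $\ell\mid\nu$, irreducibility forces the $\ell$-part of the kernel of a polarization to be some $A[\ell^a]$. Dividing by these powers, we obtain a polarization of degree prime to $\nu$.

Write $H=\bigoplus\Z/\nu_i\Z$, and take $M=\Hom(H,A[\nu])=\bigoplus A[\nu_i]$. Its slopes are at most the exponents of $\mathfrak n$, so the number $B$ of Notation \ref{not:main} is allowed in Notation \ref{not:module}.

By Burnside's theorem and Nakayama's lemma, $\Lambda[G_K]$ surjects onto $\operatorname{End}(A[\nu])$. By Morita equivalence, the submodules of $M$ are therefore the $\Hom(H/H',A[\nu])$. Likewise, the equivariant pairings on $M$ are the products of the Weil pairing with bilinear forms on $H^\vee$. The alternating ones come from symmetric forms, so $|\Omega|=|\Sym^2H|$.

Let each $\xi_z$ range over the Kummer image of $\bigoplus_iA_\chi(K_z)/\nu_i$. Since $A_\chi(K_z)$ has a pro-$p$ subgroup of finite index, there are exactly $h^0$ choices in total. Each $\omega\in\Omega$, viewed as a map $M\to M^*$, is a matrix of multiplication maps between the $A[\nu_i]$. So it preserves Kummer images, and $\omega(\xi_z\cup\xi_z)=0$ by Tate local duality.

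On $U$ the Selmer condition is the unramified condition. As $A_\chi(K)[\nu]=0$, we have $\bigoplus_i\Sel_{\nu_i}(A_\chi)=\Hom(H,\Sel_\nu(A_\chi))$, and the primitive classes are the injections. There are $\#\Surj(\Sel_\nu(A_\chi),H)$ of these. Summing Theorem \ref{thm:module} over the $h^0$ choices of $(\xi_z)$ proves the claim.\qed

\section{From the moments to the distribution}\label{sec:distribution}

In this section we show that $k$ moments determine the distribution up to $\exp(-ck^2)$ once the parity is known, and we conclude.

\subsection{Parity}

\begin{lemma}\label{lem:parity}
The root number $(-1)^\epsilon$ of $A_\chi$ depends only on the $\chi_z$. Under the hypotheses of Theorem \ref{thm:main}, $\Sel_\nu(A_\chi)\simeq\Lambda^\epsilon\oplus G^2$ for some $\Lambda$-module $G$.
\end{lemma}

\begin{proof}
At a place $v\in U$ the local root number is $\chi_v(-1)^r$. By reciprocity, the product of these is $\prod_{z\in Z}\chi_z(-1)^r$. This proves the first claim.

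Trihan and Yasuda \cite{TY} prove that the corank of $\Sel_{\ell^\infty}(A_\chi)$ is congruent to $\epsilon$ modulo $2$ for every $\ell$. The polarization of \S\ref{ss:selmer} makes the Cassels--Tate pairing a perfect antisymmetric pairing on the quotient of this group by its divisible part \cite{Fl}. As $\ell$ is odd, that quotient is the square of a group. Finally, $\Sel_\nu$ is the $\nu$-torsion of $\prod_{\ell\mid\nu}\Sel_{\ell^\infty}$, because $A_\chi(K)[\nu]=0$.
\end{proof}

\subsection{Interpolation}

The group $\Sel_\nu^{\mathrm{BKLPR},\epsilon}$ also has the form $\Lambda^\epsilon\oplus G^2$. Its expected number of surjections onto $H$ is $|\Sym^2H|$ \cite[Proposition 2.3.1]{EL}.

\begin{proposition}\label{prop:interpolation}
Let $\mathcal S=\Lambda^\epsilon\oplus G^2$ be a random finite $\Lambda$-module, and let $0\le\theta\le1$. Suppose that $\left|\EE\,\#\Surj(\mathcal S,H)-|\Sym^2H|\right|\le\theta$ for all $H$ with at most $k$ generators. Then the total variation distance between $\mathcal S$ and $\Sel_\nu^{\mathrm{BKLPR},\epsilon}$ is
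\[O\left(\exp(-c_3k^2)+\theta\exp(c_4k^2)\right),\]
where $c_3,c_4>0$ and the implied constant depend only on $\nu$.
\end{proposition}

\begin{proof}
We may assume that $\nu>1$ and that $k$ is large. Let $a$ be the largest exponent in $\nu$. Put $u=\lfloor k/(8a^3)\rfloor$ and $m=k-a^3u\ge7k/8$.

For $\ell^i\mid\nu$ with $i\ge1$, write $t=\ell^2$ and $x_{\ell,i}=|G[\ell^i]|^2=t^{d_{\ell,i}}$. These numbers determine $G$, and $d_{\ell,i}\le ad_{\ell,1}$. A monomial of degree at most $k$ in the variables of each $\ell$ equals $|\Hom(\mathcal S,H)|/|H|^\epsilon$ for some $H$ with at most $k$ generators. In the model, its expectation is $|H|^{-\epsilon}\sum_{H'\subset H}|\Sym^2H'|$. This is multiplicative over $\ell$ and at most $\exp(O(k^2))$. For $\mathcal S$, the expectation differs from this by a factor in $[1-\theta,1+\theta]$. In the model, the $\ell$-binomial theorem gives
\begin{equation}\label{eq:mom}
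\EE\,x_{\ell,1}^j\le\prod_{i=1}^j(1+\ell^i)\le2\ell^{j(j+1)/2}.
\end{equation}
By Markov's inequality with $j=u$, both distributions give mass $O(3^{-u^2})$ to the groups with some $d_{\ell,1}>u$. The number of remaining groups is polynomial in $k$. Fix one of them, with invariants $b_{\ell,i}$.

For $0\le b\le j$, consider the Lagrange polynomial
\[P_{b,j}(x)=\prod_{0\le i\le j,\ i\ne b}\frac{x-t^i}{t^b-t^i}.\]
As $t\ge9$, its denominator has absolute value at least $\frac12t^{j(j+1)/2}$. So the absolute values of its coefficients have bounded sum. At $x=t^d$ it equals $1_{d=b}$ if $d\le j$, and it has size at most $2t^{-j(j+1)/2}x^j$ if $d>j$. Put
\[F_\ell=P_{b_{\ell,1},m}(x_{\ell,1})\prod_{i\ge2}P_{b_{\ell,i},au}(x_{\ell,i}).\]
This has degree at most $k$. When $d_{\ell,1}\le m$, it equals the indicator of the event that $d_{\ell,i}=b_{\ell,i}$ for all $i$. In all cases it differs from that indicator by at most
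\[\Psi_\ell=2^a\ell^{-m(m+1)}x_{\ell,1}^k.\]
By \eqref{eq:mom}, $\EE\,\Psi_\ell=O(3^{-k^2/4})$ in the model. Now $\prod_\ell F_\ell$ differs from the indicator of our group by at most $\prod_\ell(1+\Psi_\ell)-1$, whose expectation is $O(3^{-k^2/4})$ for both distributions. The two expectations of $\prod_\ell F_\ell$ differ by at most $\theta\exp(O(k^2))$. Summing over the remaining groups finishes the proof.
\end{proof}

\subsection{Proving the main results}\label{ss:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\mu=\min(n,\log q)$. By enlarging $c_1$, we may assume that $\mu$ is large in terms of $\nu$ and $r$. Let $k=\lfloor c_5\mu\rfloor$, with $c_5>0$ small in terms of $\nu$ and $r$. A $\Lambda$-module with $k$ generators has order at most $\nu^k$. Since $n\ge400B$, Theorem \ref{thm:moments} applies to all such modules. By Lemma \ref{lem:parity}, we may apply Proposition \ref{prop:interpolation} with $\theta=q^{-n/100}\le\exp(-\mu^2/100)$. This gives \eqref{eq:main} once $c_4c_5^2\le1/200$.
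\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The family is the union of the $2^{|Z|}$ sets $\Tw_n$ for which every $\chi_z$ is unramified. By Lemma \ref{lem:count}, their sizes agree up to factors $1+O(q^{-n/5})$. Twisting by the nontrivial unramified character at $z$ multiplies the local root number by $(-1)^{\ord_z\mathfrak n}$. Since some exponent is odd, each value of $\epsilon$ occurs for half of these sets. Apply Theorem \ref{thm:main} to each of them.
\end{proof}

\end{document}
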